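# Local energy decay on black holes that never settle down

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove energy boundedness and integrated local energy decay, with an arbitrarily small loss of derivatives, for scalar waves on spacetimes that stay close to the subextremal Kerr family. No symmetry and no decay in time are assumed, and the mass and spin may drift slowly by large amounts. For perturbations of size $\varepsilon$, the optimal loss in the higher order estimates is comparable to $\varepsilon$. The result follows from a general theorem on slowly varying black holes with normally hyperbolic trapping: mode stability of the frozen operators implies local energy decay.

## 1. Introduction

### 1.1 Previous results

Metcalfe, Sterbenz and Tataru [MST] showed that, on stationary nontrapping backgrounds, local energy decay is equivalent to the absence of growing modes and real resonances. They extended the theory to slowly varying, almost symmetric operators, which need not converge as $t\to\infty$. They named the black hole case as the next goal. The best results known to me in that case are the following.

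* **Stationary metrics.** Local energy decay holds on Schwarzschild [BS, DR1, MMTT], on slowly rotating Kerr [TT, AB], and on all subextremal Kerr spacetimes [DRS]. The last result uses mode stability [Wh, SR]. Estimates at the trapped set persist under stationary perturbations [WZ, D, NZ]. See [ST] for boundedness under stationary axisymmetric $C^1$ perturbations.
* **Metrics that converge to one Kerr metric at a polynomial rate.** See [MTT, LT, H1] and, for the full subextremal range, [MS, DHRT2, H2]. Estimates of this type underlie the proofs of nonlinear stability of Kerr [H3, Sz].
* **Non-decaying lower order terms.** Holzegel and Kauffman [HK] keep the exact Kerr metric and add a small first order term, which is stationary and axisymmetric in their main theorem. They lose one derivative.

Here the metric itself may depend on time forever. This cannot be treated by perturbing the Kerr estimate, because trapping already costs derivatives. There is also a new effect: a trapped ray can be blue-shifted at an exponential rate.

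We treat scalar equations, with asymptotic flatness of the type used in [MST]. We do not treat the radiating asymptotics at null infinity allowed in [MS, H2].

### 1.2 Setting

Let $X=\{x\in\mathbb R^3: r=|x|\ge1\}$. On $[0,\infty)\times X$ consider
$$P=\partial_i g^{ij}\partial_j+B^i\partial_i+W,\qquad 0\le i,j\le3,\quad \partial_0=\partial_t .$$
The coefficients are smooth, $g$ is real and Lorentzian, and $B,W$ are complex. This includes $|\det\mathbf g|^{1/2}\Box_{\mathbf g}$ for a metric $\mathbf g$. Fix $\sigma\in(0,1]$ and constants $C_{l\beta}$, and let $\mathfrak m$ be the Minkowski metric. All operators are assumed to satisfy
$$
\begin{aligned}
|\partial_t^l\partial_x^\beta(g-\mathfrak m)|&\le C_{l\beta}\,r^{-\sigma-|\beta|-\min(l,2)},\\
|\partial_t^l\partial_x^\beta B|&\le C_{l\beta}\,r^{-1-\sigma-|\beta|-\min(l,1)},\\
|\partial_t^l\partial_x^\beta W|&\le C_{l\beta}\,r^{-2-\sigma-|\beta|}.
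\end{aligned}\tag{1.1}
$$
Let $\{P_b\}$ be a smooth family of stationary operators with $g_b^{00}<0$ and $B_b=0$, where $b$ ranges over a compact convex subset $\mathfrak B$ of a Euclidean space.

**Definition.** $P$ is *$(\varepsilon,N)$-adiabatic* if there is a smooth path $b(t)\in\mathfrak B$ with $|b'|\le\varepsilon$ and the following property. For each $t_0$, the coefficients of $P-P_{b(t_0)}$ and their spacetime derivatives of order at most $N$ are bounded by $\varepsilon$ on $\{t=t_0,\ r\le1/\varepsilon\}$.

Write $\partial=(\partial_t,\nabla)$ and let $\{\chi_j\}$ be a dyadic partition of unity in $r$. On a time interval $[0,T]$ put
$$\|w\|_{LE}=\sup_j2^{-j/2}\|\chi_jw\|_{L^2L^2},\qquad \|f\|_{\mathcal Y^s}=\sum_j2^{j/2}\|\chi_jf\|_{L^2H^s},$$
$$\|u\|_{\mathcal X^k}=\|\partial u\|_{L^\infty H^k}+\sum_{|\beta|\le k}\|\partial_x^\beta\partial u\|_{LE}+\|u/r\|_{LE}.$$
Sobolev spaces on $X$ are defined by restriction from $\mathbb R^3$. The norm $\mathcal X^k$ does not degenerate at the horizon or at the trapped set. We study the estimate
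$$\|u\|_{\mathcal X^k}\le C\big(\|\partial u(0)\|_{H^{k+\delta}}+\|Pu\|_{\mathcal Y^{k+\delta}}\big)\tag{1.2}$$
for smooth $u$ with bounded spatial support, with $C$ independent of $T$. No boundary condition is imposed at $r=1$.

### 1.3 Results

The *Kerr family* is $P_b=|\det\mathbf g_b|^{1/2}\Box_{\mathbf g_b}$, where $b=(M,\mathfrak a)$ ranges over any compact convex subset of $\{|\mathfrak a|<M\}$. We use the horizon-penetrating coordinates of §7, in which $r=1$ lies inside the black hole.

**Theorem A.** *For the Kerr family and each integer $k\ge0$ there is $N$ such that the following hold.*

1. *For every $\delta>0$ there are $\varepsilon,C>0$ such that (1.2) holds for every $(\varepsilon,N)$-adiabatic $P$.*
2. *If $k\ge1$, there is $C_k$ such that for all small $\varepsilon>0$, (1.2) holds with $\delta=C_k\varepsilon$ and $C=C(k,\varepsilon)$ for every $(\varepsilon,N)$-adiabatic $P$.*

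This covers small perturbations with arbitrary time dependence. It covers large drift: take any path $b(\cdot)$ in $\mathfrak B$ with bounded derivatives and a large $L$, and interpolate between $g_{b(t/L)}$ in $r\le L$ and $g_{b(0)}$ in $r\ge2L$.

It also covers convergence without a rate. If the coefficients converge to those of Kerr locally uniformly as $t\to\infty$, then by (1.1) so do their derivatives. So (1.2) holds for every $k$ and $\delta$ from a sufficiently late initial time.

**Theorem B.** *Fix a subextremal Kerr metric. There is $c>0$ with the following property. For every small $\varepsilon>0$ there is a time-periodic metric, equal to Kerr outside a fixed compact spatial set and $O(\varepsilon)$-close to it in every $C^N$, whose wave operator violates (1.2) whenever $\delta<c(k+1)\varepsilon$.*

So energy boundedness without loss is false, and the loss in Theorem A(2) has the optimal order in $\varepsilon$. Moreover, for a fixed perturbation no finite loss need work for all $k$.

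We now state the general theorem. Factor the principal symbol as
$$g\big((\tau,\xi),(\tau,\xi)\big)=-n^2(\tau+a)(\tau+a'),\qquad n^2=-g^{00},\quad d:=\tfrac12(a-a')>0 .$$
The vector field $V=\partial_t+H_a$ generates the null geodesic flow, parametrized by $t$. It descends to $S^*X$, and we call its integral curves *rays*. Functions on $S^*X$ are identified with functions homogeneous of degree zero. We write $H_b$ for $H_a$ when $P=P_b$, and $\{f,\cdot\}=H_f$. All objects in the following hypotheses depend smoothly on $b$.

* **(G1) Horizon.** $H_br<0$ at $r=1$. There are a compact set $\mathcal R_b\subset S^*X\cap\{r>1\}$ and a function $\varrho_b\ge0$ near it, vanishing exactly on $\mathcal R_b$, with $H_b\varrho_b\ge c\varrho_b$ for some $c>0$.
* **(G2) Trapping.** There is a compact set $K_b\subset S^*X\cap\{r>1\}$, disjoint from $\mathcal R_b$, defined in a neighbourhood by $y_+=y_-=0$, where
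$$H_by_\pm=\mp c_\pm y_\pm,\qquad c_\pm>0,\qquad \{y_+,y_-\}>0 .$$
The differential of the flow restricted to $K_b$ is $O(e^{\eta|t|})$ for every $\eta>0$.
* **(G3) Red shift.** There is $\lambda_b>0$, homogeneous of degree one and equal to $|\xi|$ for large $r$, with $H_b\lambda_b=0$ near $K_b$ and $H_b\lambda_b<0$ on $\mathcal R_b$.
* **(G4) Global flow.** As $t\to-\infty$, every ray tends to $\mathcal R_b$, to $K_b$ or to infinity. In the second case it lies in $K_b$, or it exits through $r=1$, or it tends to infinity as $t\to+\infty$.

Put $\mathcal L=\partial_t+\partial_r+1/r$. A *mode* of $P_b$ is a solution $e^{i\omega t}U(x)$ of $P_bu=0$ with $\operatorname{Im}\omega\le0$ and $0\ne U\in H^1_{loc}(X)$, such that
$$r^{-s}(\omega U,\nabla U,U/r)\in L^2\ \text{ for all }s>\tfrac12,\qquad r^{(p-1)/2}(i\omega+\partial_r+1/r)U\in L^2\ \text{ for some }p>0.\tag{1.3}$$
This corresponds to the three obstructions in [MST]: growing eigenfunctions, real outgoing resonances, and zero resonances.

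**Theorem C.** *The conclusions of Theorem A hold for every family $\{P_b\}$ that satisfies (G1)–(G4) and has no modes.*

**Method.** We construct the stable and unstable hypersurfaces of the time-dependent flow, in the spirit of Fenichel [F]. We insert them into the logarithmic escape function of [SZ, WZ]. The uncertainty principle then trades $\delta$ derivatives for a damping rate $c\delta$, which beats the blue shift if $\varepsilon\ll\delta$. A variable order weight, as in [FS], makes this global, and the horizon is treated as a source, as in [DR1, V]. Bounded frequencies are handled by compactness, the $r^p$ multiplier of [DR2], and slowly varying exponential weights. No conserved energy is used, so superradiance needs no separate treatment.

## 2. Preliminaries

In §§2–6 we assume (G1)–(G4), and $P$ is $(\varepsilon,N)$-adiabatic with $\varepsilon$ small. We may assume $\delta\le1/100$. Constants never depend on $T$ or on the particular $P$. Fix
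$$\alpha=\tfrac12+\tfrac\sigma8,$$
and a smooth nondecreasing function $\Theta$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.

By (G1) there are $1<r_1<r_2<r_3$ such that $dr/dt\le-c$ on all causal curves in $r\le r_3$, and $K_b,\mathcal R_b\subset\{r>r_3\}$. Extend $P$ to $r<1$ as a uniformly hyperbolic operator whose coefficients have bounded derivatives. The extension does not affect forward solutions on $X$. We thus have the usual *local estimates*: well-posedness in every $H^{s+1}\times H^s$, with bounds $Ce^{Ct}$. Solutions in $H^1$ with $L^2$ source are unique and are limits of smooth solutions.

Let $P^e$ be the operator on $\mathbb R^3$ obtained by multiplying $(g-\mathfrak m,B,W)$ by $\Theta(2r/R_0)$. In norms on $\mathbb R^3$, replace $r$ by $\langle x\rangle$.

**Lemma 2.1.** *Let $R_0$ be large, depending on $k$.*

(a) $\|u\|_{\mathcal X^k}\lesssim\|\partial u(0)\|_{H^k}+\|P^eu\|_{\mathcal Y^k}$.

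(b) *If $u$ has zero data and is supported in $r\ge R_0$, and $0<p<\sigma$, then* $\|r^{(p-1)/2}\mathcal Lu\|_{L^2L^2}\lesssim\|r^{(p+1)/2}Pu\|_{L^2L^2}$.

*Proof.* For $k=0$, (a) is local energy decay for small asymptotically flat perturbations of $\Box$, proved in [MT] and recalled in [MST, §1.2]. For $k>0$, divide by $g^{00}$ and commute with $\partial_x^\beta$. The commutators have $\mathcal Y^0$ norm $O(R_0^{-\sigma})\|u\|_{\mathcal X^k}$ and are absorbed.

For (b), let $\nabla_{\rm ang}$ be the angular part of the gradient. In flat space,
$$-\operatorname{Re}\!\int r^p\,\Box u\,\overline{\mathcal Lu}\,dx=\frac d{dt}\!\int\frac{r^p}2\big(|\mathcal Lu|^2+|\nabla_{\rm ang}u|^2\big)dx+\!\int r^{p-1}\Big(\frac p2|\mathcal Lu|^2+\big(1-\frac p2\big)|\nabla_{\rm ang}u|^2\Big)dx .$$
Now consider the contribution of $P-\Box$. After one integration by parts, its second derivative terms have the form $\frac12r^p(g-\mathfrak m)^{ij}(\partial_t+\partial_r)(\partial_iu\,\partial_j\bar u)$. Integrate by parts once more. The bulk errors are $O(r^{p-1-\sigma})|(\partial u,u/r)|^2$, and the errors at $t=T$ are $O(r^{p-\sigma})|(\partial u,u/r)|^2$. By Hardy's inequality and $p<\sigma$, their integrals are $O(\|u\|_{\mathcal X^0}^2)$. Conclude by (a) and Cauchy–Schwarz. ∎

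**Reduction.** In proving (1.2), or (5.1) below, we may assume that
$$u=0\ \text{ for }t\le T_*,\qquad f:=Pu\ \text{ is supported in } r\le R_*.\tag{2.1}$$
Here $T_*$ is any prescribed constant, and $R_*\ge R_0$ depends on it.

To see this, let $\chi=\Theta(r/R_0)$. Solve $P^eu^e=\chi Pu$, with $\chi$ times the data of $u$. Lemma 2.1(a) bounds $u^e$ in $\mathcal X^k$. Interpolating it between $k$ and $k+1$ bounds $[P,\chi]u^e$ in $L^2H^{k+\delta}$ by the right side of (1.2). The difference $u-\chi u^e$ has data and source in $r\le2R_0$. Multiply it by $\Theta(t-T_*)$, and bound the errors by the local estimates.

**Lemma 2.2.** *Under (2.1),*
$$\|u\|_{\mathcal X^k}\lesssim\|f\|_{L^2H^k}+\|(u,\partial u)\|_{L^2H^k(r_2\le r\le3R_*)}.$$

*Proof.* Apply Lemma 2.1(a) to $\Theta(r/R_*)u$. Next let $\chi=1$ on $r\le r_2$, with support in $r\le r_3$. A signal emitted in $r\le r_3$ leaves $X$ in bounded time. Duhamel's formula and the local estimates therefore bound $(\chi u,\partial(\chi u))$ in $L^2H^k$ by $\|P(\chi u)\|_{L^2H^k}$. Finally, the $L^\infty H^k$ bound on bounded sets follows from the $L^2H^k$ bound by local estimates on unit time intervals. ∎

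## 3. The time-dependent flow

Objects indexed by $b$ are now evaluated at $b=b(t)$, and we often drop the index. Put $\mathcal U(\rho)=\{|y_+|,|y_-|<\rho\}$. By (G3), $V\log\lambda=O(\varepsilon)$ on $\mathcal U(\rho)$ for small $\rho$.

**Lemma 3.1.** *Given $N_0$, let $N$ be large, then $\rho$ small, then $\varepsilon$ small. For every $T$ there are smooth functions $Y_\pm$ on $\mathcal U(\rho)$, for $0\le t\le T$, homogeneous of degree $1/2$, such that*
$$VY_\pm=\mp\nu_\pm Y_\pm,\qquad \nu_\pm\ge c,\qquad\{Y_+,Y_-\}\ge c .$$
*The constant $c>0$ and the $C^{N_0}_{x,\xi}$ bounds of $Y_\pm,\nu_\pm$ on $|\xi|=1$ are independent of $t$, $T$ and $\varepsilon$.*

*Proof.* Since $\mathfrak B$ is convex, we can identify all $K_b$ with one manifold $K$. Choose coordinates $(y_+,y_-,z)$, $z\in K$, depending smoothly on $b$. Let $\Gamma=[-\rho,\rho]_{y_-}\times K$ and $J=N_0+1$, and choose $c_0>0$ with $c_\pm\ge c_0$. Then
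$$V=\partial_t+F\partial_{y_+}+Z,\qquad F=-c_+y_++O(\varepsilon),\qquad Z=Z_b+O(\varepsilon),$$
with errors in $C^J$. Here $Z$ and $Z_b$ are vector fields on $\Gamma$ depending on $y_+$.

*An adapted metric.* Let $\Phi_s$ be the flow of $H_b$ on $K$, and let $\gamma_0$ be a Riemannian metric on $K$. The subexponential bound in (G2) is uniform in $b$, by submultiplicativity and compactness. For small $\eta$ and then large $S$, the metric
$$\gamma_K=\int_{-S}^Se^{-\eta|s|}\Phi_s^*\gamma_0\,ds$$
satisfies $\operatorname{Lie}_{H_b}\gamma_K\ge-2\eta\gamma_K$, by integration by parts in $s$.

On $\Gamma$ put $\gamma=\gamma_K+A_0\,dy_-^2$. At $y_-=0$, its Lie derivative along $Z_b|_{y_+=0}$ is the sum of $\operatorname{Lie}_{H_b}\gamma_K$, the term $2A_0c_-dy_-^2$, and cross terms bounded independently of $A_0$. Taking $\eta$ small, $A_0$ large and $\rho$ small, we obtain
$$\operatorname{Lie}_{Z_b|_{y_+=0}}\gamma\ge-\frac{c_0}{2J}\gamma\quad\text{on }\Gamma.$$

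*The unstable hypersurface.* Solve by characteristics
$$\partial_t\phi+(Z|_{y_+=\phi})\phi=F|_{y_+=\phi}\ \text{ on }\Gamma,\qquad\phi(0)=0 .$$
The field $Z$ points outward at $y_-=\pm\rho$, so no boundary condition is needed. The solution stays smooth as long as its $C^1$ norm stays small.

Suppose $\|\phi\|_{C^J}\le\sqrt\varepsilon$ on some initial time interval. Then $\tilde Z=Z|_{y_+=\phi}$ is bounded in $C^J$, and $(\partial_t+\operatorname{Lie}_{\tilde Z})\gamma\ge-(c_0/J)\gamma$. The equation reads $(\partial_t+\tilde Z+c_+)\phi=O_{C^J}(\varepsilon)$. For a fixed connection $\nabla$ on $\Gamma$, the commutator $[\nabla^j,\operatorname{Lie}_{\tilde Z}+c_+]$ has order less than $j$, and its coefficients are bounded for $j\le J$. Hence
$$(\partial_t+\tilde Z)|\nabla^j\phi|_\gamma\le-\frac{c_0}2|\nabla^j\phi|_\gamma+C\sum_{i<j}|\nabla^i\phi|_\gamma+C\varepsilon,\qquad 0\le j\le J .$$
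Induction on $j$ gives $\|\phi\|_{C^J}\le C\varepsilon$. This improves the assumption, so the bound holds for all time.

The function $V(y_+-\phi)$ vanishes on $y_+=\phi$, and its $y_+$ derivative is $-c_++O(\rho)+O(\varepsilon)$. Thus $Y_+=\lambda^{1/2}(y_+-\phi)$ satisfies the required equation. Construct $Y_-$ in the same way, backward from $t=T$. Finally, $\{Y_+,Y_-\}=\lambda\{y_+,y_-\}+O(\rho)+O(\varepsilon)$. ∎

Choose $\varrho_0$ and $\rho$ so small that $\mathcal V=\{\varrho<2\varrho_0\}$ and $\mathcal U(\rho)$ are disjoint subsets of $\{r>r_3\}$, and $V\log\lambda\le-c$ on $\mathcal V$.

Let $\vartheta=x\cdot\xi/(r|\xi|)$. By (1.1),
$$Vr=\vartheta+O(r^{-\sigma}),\qquad V\vartheta=\frac{1-\vartheta^2}r+O(r^{-1-\sigma}),\qquad V\log|\xi|=O(r^{-1-\sigma}).\tag{3.1}$$
Put $G_\infty=-\vartheta(1-r^{-\sigma/4})\Theta(2r/R_1)$. For $R_1$ large, $G_\infty$ vanishes on $\mathcal U(\rho)\cup\mathcal V$, and (3.1) gives
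$$VG_\infty+(k+1)|V\log\lambda|+\frac{|B\cdot(-a,\xi)|}{2dn^2}\le-cr^{-2\alpha}\qquad(r\ge R_1).\tag{3.2}$$
Define
$$\mathcal S=\{r_1\le r\le R_1\}\setminus\big(\mathcal U(\rho/8)\cup\mathcal V\big).$$
Let $S^{j,l}$ be the class of symbols with $|\partial_x^\beta\partial_\xi^{\beta'}p|\lesssim\langle\xi\rangle^{j-|\beta'|}\langle x\rangle^{l-|\beta|}$, uniformly in $t$. Unless stated otherwise, homogeneous symbols are multiplied by $\Theta(2|\xi|)$.

**Lemma 3.2.** *There is $T_1$ such that, for small $\varepsilon$ and $t\ge T_1$, there is a degree zero symbol $m\in S^{0,0}$ with $Vm\in S^{0,-1}$ and*
$$|m|\le T_1,\qquad Vm\le0\ \text{ on }r\ge r_1,\qquad Vm\le-1\ \text{ on }\mathcal S.$$

*Proof.* Let $\beta_0(r)$ be nonincreasing, equal to $1$ near $r=1$, and supported in $r<r_1$. Put
$$\beta_{in}=\Theta(r/R_1)\Theta(-4\vartheta)+\big(1-\Theta(\varrho/\varrho_0)\big),\qquad\beta_{out}=\Theta(r/R_1)\Theta(4\vartheta)+\beta_0,$$
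where $1-\Theta(\varrho/\varrho_0)$ is extended by zero outside $\mathcal V$. By (G1) and (3.1), $V\beta_{in}\le0\le V\beta_{out}$ for small $\varepsilon$. If $z(\cdot)$ is the ray through $z$ at time $t$, define
$$m(t,z)=\int_{t-T_1}^t\beta_{in}(s,z(s))\,ds-\int_t^{t+T_1}\beta_{out}(z(s))\,ds,$$
with $\beta_{out}=1$ after the ray has left $X$. Along the ray,
$$Vm=[\beta_{in}(t)-\beta_{in}(t-T_1)]+[\beta_{out}(t)-\beta_{out}(t+T_1)],$$
and both brackets are nonpositive.

Both cutoffs vanish on $\mathcal S$. By (3.1), $V(r\vartheta)\to1$ at infinity, so $\vartheta\to\pm1$ along rays escaping as $t\to\pm\infty$. By (G4), every frozen ray through $\mathcal S$ therefore reaches the interior of $\{\beta_{in}=1\}$ in the past or the interior of $\{\beta_{out}=1\}$ in the future. By compactness this takes time at most $T_1$, uniformly in $b$. For small $\varepsilon$ the same holds for the true rays, so one bracket equals $-1$.

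The symbol bounds hold because only bounded times are involved, and the flow has bounded derivatives in $(2^{-j}x,\xi/|\xi|)$ on $r\approx2^j$. Finally, cut $m$ off in $r<r_1$. ∎

## 4. The gain at the trapped set

Let $\operatorname{Op}$ be the Weyl quantization in $x$, and $\operatorname{Op}_h(p)=\operatorname{Op}(p(x,h\xi))$. For a weight $w_0$, let $S(w_0)$ be the symbol class of the metric
$$\mathsf g=\langle\xi\rangle dx^2+\langle\xi\rangle^{-1}d\xi^2 .$$
We use two facts from the Weyl calculus [Hö, §§18.4–18.6].

* Compositions under $\operatorname{Op}_h$ in these classes have the usual expansion in powers of $h$, and $\operatorname{Op}_hS(1)$ is uniformly bounded on $L^2$.
* For fixed $h$, when one factor is an ordinary symbol, each successive term of the expansion, and the remainder, gains $\langle\xi\rangle^{-1/2}$.

Only finitely many seminorms are used. This fixes $N_0$, and then $N$ and $\rho$.

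Choose cutoffs $\chi_0,\psi,\tilde\chi$, functions of $y_\pm$ with values in $[0,1]$, as follows:

* $\chi_0=1$ on $\mathcal U(\rho/3)$, with support in $\mathcal U(\rho/2)$;
* $\psi=0$ on $\mathcal U(\rho/8)$, and $\psi=1$ outside $\mathcal U(\rho/4)$;
* $\tilde\chi=1$ on $\mathcal U(\rho/2)$, with support in $\mathcal U(\rho)$.

For $0<\mu\le1/100$ put
$$\chi=\chi_0\Theta(|\xi|),\qquad G_0=\log\langle Y_+\rangle-\log\langle Y_-\rangle,\qquad G=\chi^2G_0,\qquad Q=\operatorname{Op}_h(e^{\mu G}).$$
Then $|G|\le C+\frac12\log\langle\xi\rangle$, and the derivatives of $G$ of positive order are bounded with respect to $\mathsf g$.

The weight $e^{\mu G}$ is temperate. Indeed, if $D^2=\mathsf g_z(z-z')$, then $|G(z)-G(z')|\le C+C\log(1+D)$. For $D\ge\langle\xi\rangle^{1/4}$ this follows from the size bound on $G$. For $D\le\langle\xi\rangle^{1/4}$ it follows from $|Y_\pm(z)-Y_\pm(z')|\lesssim D$ and $|\chi(z)-\chi(z')|\lesssim\langle\xi\rangle^{-1/4}$. Thus $e^{\pm\mu G}\in S(e^{\pm\mu G})$, uniformly in $\mu$.

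**Lemma 4.1.** *There are $h,c_1,C_1>0$, independent of $\mu$, $\varepsilon$ and $T$, such that for Schwartz functions $w$,*
$$\|\operatorname{Op}_h(p)w\|\lesssim\|Qw\|\qquad\text{for }p\in S(e^{\mu G}),\tag{4.1}$$
$$\operatorname{Re}\langle\operatorname{Op}_h(Ve^{\mu G})w,Qw\rangle\le\mu\big\langle\operatorname{Op}(-c_1+C_1\psi^2\log\langle\xi\rangle)Qw,Qw\big\rangle+C\|w\|^2_{H^{-1/5}}.\tag{4.2}$$

*Proof.* Let $Q'=\operatorname{Op}_h(e^{-\mu G})$. Both $QQ'$ and $Q'Q$ lie in $I+h\operatorname{Op}_hS(1)$. For small $h$ they are invertible on $L^2$ and on the semiclassical space $H_h^{-1}$. So $Q$ is injective on $H^{-1}$, and $w=Q'(QQ')^{-1}Qw$. This proves (4.1), uniformly in small $h$.

By Lemma 3.1,
$$VG=-f_+^2-f_-^2+G_0V(\chi^2),\qquad f_\pm=\chi\,\nu_\pm^{1/2}\,Y_\pm/\langle Y_\pm\rangle\in S(1).$$
Let $F_\pm=\operatorname{Op}_h(f_\pm)$. The calculus gives
$$\operatorname{Op}_h(f_\pm^2e^{\mu G})=\Big(F_\pm^2-\frac h{2i}\operatorname{Op}_h\{f_\pm^2,\mu G\}\Big)Q+h^2\operatorname{Op}_hS(e^{\mu G}).$$
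The term of order $h$ in the parentheses is skew-adjoint. By (4.1),
$$\operatorname{Re}\langle\operatorname{Op}_h(f_\pm^2e^{\mu G})w,Qw\rangle=\|F_\pm Qw\|^2+O(h^2)\|Qw\|^2.\tag{4.3}$$

Let $\psi_1=1-(1-\psi)\Theta(|\xi|/2)$. Near any point where $\psi_1\ne1$ we have $\chi=1$. If $f_\pm$ are also small there, then $Y_\pm$ are small, and $\{f_+,f_-\}$ is close to $(\nu_+\nu_-)^{1/2}\{Y_+,Y_-\}$. Therefore
$$\{f_+,f_-\}+C(f_+^2+f_-^2+\psi_1^2)\ge c\quad\text{everywhere}.$$
Apply Gårding's inequality to this symbol, and combine it with
$$F_+^2+F_-^2\ge i[F_+,F_-]=h\operatorname{Op}_h\{f_+,f_-\}+O(h^2).$$
The result is
$$(1+Ch)(F_+^2+F_-^2)\ge ch-C'h^2-Ch\operatorname{Op}_h(\psi_1)^2 .$$
Now fix $h$ so small that $ch$ dominates the $h^2$ errors here and in (4.3). The terms $-f_\pm^2$ then contribute at most
$$-\mu c_1\|Qw\|^2+C\mu\|\operatorname{Op}_h(\psi_1)Qw\|^2$$
to the left side of (4.2).

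Put $\Psi=\operatorname{Op}(\psi\sqrt{\log\langle\xi\rangle})$. For large $\xi$ we have $\psi_1=\psi$, and $\psi=1$ on the support of $V(\chi^2)$. Also $G_0\in S(\log(2+|\xi|))$ there. Hence
$$\operatorname{Op}_h\big(e^{\mu G}G_0V(\chi^2)\big)=\Psi\operatorname{Op}_h(p)\Psi\quad\text{for some }p\in S(e^{\mu G}),$$
modulo an operator of order $-\frac12+\mu$. The commutator $[\Psi,Q]$ has this order too. These errors produce quadratic forms in $w$ of order at most $-2/5$. Applying (4.1) to $\Psi w$, we see that this term and the $\psi_1$ term together contribute at most $C_1\mu\|\Psi Qw\|^2+C\|w\|_{H^{-1/5}}^2$. This proves (4.2). ∎

## 5. The high frequency estimate

The next result does not use mode stability.

**Proposition 5.1.** *For each $k$ there are $N$ and $c_2>0$ with the following property. For each $\delta\in(0,1/100]$ there are $C,R$ such that every $(\varepsilon,N)$-adiabatic $P$ with $\varepsilon\le c_2\delta$ satisfies*
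$$\|u\|_{\mathcal X^k}\le C\big(\|\partial u(0)\|_{H^{k+\delta}}+\|Pu\|_{\mathcal Y^{k+\delta}}+\|u\|_{L^2L^2(r\le R)}\big).\tag{5.1}$$

*Proof.* Assume (2.1) with $T_*=T_1$. Let $\kappa(r)$ be nondecreasing, equal to $0$ for $r\le r_1$ and to $1$ for $r\ge r_2$. Let $\kappa_0(r)$ vanish near $r\le1$ and equal $1$ near $r\ge r_1$. Put
$$\mathcal N=\|r^{-\alpha}\partial u\|_{L^2H^{k-1/10}}+\|r^{-\alpha-1}u\|_{L^2L^2}.$$

**Step 1: factorization.** With $\tilde g=n^{-2}g$ and $\tilde B^i=n^{-2}B^i+2\tilde g^{ij}\partial_j\log n$, we have $n^{-2}P=\partial_i\tilde g^{ij}\partial_j+\tilde B^i\partial_i+n^{-2}W$. Define degree zero symbols $e,e'$ by the identity in $\tau$
$$e(\tau+a')+e'(\tau+a)+Vd=\tilde B\cdot(\tau,\xi).$$
Since $\frac1{2i}\{\tau+a,\tau+a'\}=iVd$, the Weyl calculus gives
$$n^{-2}P=(D_t+\operatorname{Op}(a+ie))(D_t+\operatorname{Op}(a'+ie'))+E.\tag{5.2}$$
Here $E\in\operatorname{Op}S^{0,-1-\sigma}$, up to terms $\operatorname{Op}(p_1)D_t+\operatorname{Op}(p_2)$ with $p_i\in S^{0,0}$ supported in $|\xi|\le1$. Setting $\tau=-a$ gives
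$$e=V\log(d^{1/2}/n)-\frac{B\cdot(-a,\xi)}{2dn^2}.\tag{5.3}$$
Let $v=(D_t+\operatorname{Op}(a'+ie'))\kappa_0u$, and let $A=\operatorname{Op}(a)$, which is symmetric.

**Step 2: conjugation.** Set
$$s=k+\tfrac12+\tfrac\delta2,\qquad\mu=\frac{\delta}{8(1+C_1T_1)},\qquad q=n\,d^{-1/2}\lambda^{s+2C_1\mu m}e^{G_\infty}.$$
The order of $q$ lies between $k+\delta/4$ and $k+3\delta/4$. By (5.3), $\ell:=V\log q+e$ equals
$$\ell=(s+2C_1\mu m)V\log\lambda+2C_1\mu(Vm)\log\lambda+VG_\infty-\frac{B\cdot(-a,\xi)}{2dn^2}.\tag{5.4}$$
Before quantizing, multiply $q$ by $\Theta(|\xi|/2)$ and $\ell$ by $\Theta(|\xi|)$. Then $q\in S^{k+\delta,0}$, and $\ell\in S^{\eta,-1}$ for every $\eta>0$. The function $w=\operatorname{Op}(q)v$ satisfies
$$(\partial_t+iA)w=\operatorname{Op}(\ell)w+i\operatorname{Op}(q)n^{-2}\big(\kappa_0f+[P,\kappa_0]u\big)+w',$$
where
$$\|\langle x\rangle^{\alpha}w'\|_{L^2H^{1/4}}+\|\langle x\rangle^{-\alpha}w\|_{L^2H^{-1/5}}\lesssim\mathcal N.\tag{5.5}$$
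Indeed, each remainder gains almost one derivative and a factor $\langle x\rangle^{-1-\sigma}$, and $2\alpha\le1+\sigma$. Low frequencies cause no trouble because $q=0$ for $|\xi|\le2$. Modulo operators with Schwartz kernels, we may discard $p_1,p_2$ and replace $\kappa_0u$ by $\Theta(2|D|)\kappa_0u$, which is controlled by $\nabla(\kappa_0u)$.

**Step 3: the energy inequality.** The commutator $[\partial_t+iA,Q]$ equals $\operatorname{Op}_h(Ve^{\mu G})$ modulo order $-\frac12+\mu$, because the second order terms of a Weyl commutator cancel. The commutators of $Q$ with $\operatorname{Op}(\ell)$, $\kappa$ and $\operatorname{Op}(\tilde\chi)$ also have order $-\frac12+\mu$. All these errors decay rapidly in $x$, since $G$ has compact support in $x$. By (5.5), after pairing with $Qw$ and integrating in time, they contribute $O(\mathcal N^2)$. So does $[P,\kappa_0]u$, whose support is disjoint from that of $\kappa$.

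Differentiate $\frac12\|\kappa Qw\|^2$ in time. In the term containing $Ve^{\mu G}$ we may replace $w$ by $\operatorname{Op}(\tilde\chi)w$, with errors of the same kind, and then apply (4.2). Integration gives
$$0\le\int_0^T\langle\operatorname{Op}(p)Qw,Qw\rangle\,dt+C\|f\|_{L^2H^{k+\delta}}\|\langle x\rangle^{-\alpha}\kappa Qw\|_{L^2L^2}+C\mathcal N^2,\tag{5.6}$$
where
$$p=\kappa V\kappa+\kappa^2\operatorname{Re}\ell+\mu\tilde\chi^2\big(-c_1+C_1\psi^2\log\langle\xi\rangle\big).$$
We have $\kappa V\kappa\le0$. Four regions cover the support of $\kappa$.

* On $\mathcal U(\rho/8)$ we have $\psi=0$, $\tilde\chi=1$ and $\operatorname{Re}\ell\le C\varepsilon$, with $C$ independent of $\delta$. So $p\le-\mu c_1/2$, provided $\varepsilon\le c_2\delta$ with $c_2$ small.
* On $\mathcal V$ we have $\tilde\chi=0$ and $\operatorname{Re}\ell\le-c$, by the red shift.
* On $r\ge R_1$ we have $\tilde\chi=0$ and $\operatorname{Re}\ell\le-cr^{-2\alpha}$, by (3.2).
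* On $\mathcal S$ we have $Vm\le-1$ and $\tilde\chi\le\kappa$. So $p\le\kappa^2(C-C_1\mu\log\langle\xi\rangle)\le-\kappa^2$.

These bounds hold for large $|\xi|$. For bounded $\xi$ we have $p\le C\langle x\rangle^{-2\alpha}$, by (3.2) and $Vm\le0$. Thus
$$p\le-c\kappa^2\langle x\rangle^{-2\alpha}+C\langle x\rangle^{-2\alpha}\langle\xi\rangle^{-1}.$$
Apply the sharp Gårding inequality in $S^{\eta,-1}$ [Hö, §18.6]. Its error has order $(\eta-1,-2)$, so it contributes $O(\mathcal N^2)$. From (5.6),
$$\|\langle x\rangle^{-\alpha}\kappa Qw\|_{L^2L^2}\lesssim\|f\|_{L^2H^{k+\delta}}+\mathcal N.\tag{5.7}$$

**Step 4: conclusion.** Let $\kappa_1$ be $\kappa$ times a compactly supported cutoff equal to $1$ near $r\le3R_*$. Since $\langle\xi\rangle^{-\mu/2}\in S(e^{\mu G})$, (4.1) and (5.7) bound $\kappa_1w$ in $L^2H^{-\mu/2}$. By ellipticity of $q$, they bound $\kappa_1v$ in $L^2H^k$.

The map $\xi\mapsto-\xi$ exchanges the two halves of the characteristic set. So the same bound holds for the function $v'$ obtained by factoring in the opposite order. The difference $v'-v$ is an elliptic operator with principal symbol $2d$ applied to $\kappa_0u$. We therefore control $\kappa_1\partial u$ in $L^2H^k$, and Lemma 2.2 gives
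$$\|u\|_{\mathcal X^k}\lesssim\|f\|_{L^2H^{k+\delta}}+\mathcal N .$$

It remains to absorb $\mathcal N$. Its part in $r\ge R/2$ is $O(R^{-\sigma/8})\|u\|_{\mathcal X^k}$. On $r\le R$, interpolate $H^{k-1/10}$ between $H^k$ and $H^{-1}$. Then use $\|\nabla u\|_{H^{-1}}\lesssim\|u\|_{L^2}$ and
$$\|\partial_tu\|_{L^2H^{-1}}\le\eta\|\partial_t^2u\|_{L^2H^{-1}}+C_\eta\|u\|_{L^2L^2}.$$
The last inequality is uniform in $T$ because $u$ extends by zero to negative times. The equation bounds $\partial_t^2u$ in $L^2H^{-1}(r\le R)$ by $C_R(\|u\|_{\mathcal X^0}+\|f\|_{L^2L^2})$. Choosing $R$ large and then the interpolation parameters small proves (5.1). ∎

## 6. Bounded frequencies and the proof of Theorem C

Assume now that no $P_b$ has a mode. Write $P_{b,\omega}=e^{-i\omega t}P_be^{i\omega t}$, acting on functions of $x$.

**Lemma 6.1.** *For all $R>1$ and $\eta>0$ there is $C_\eta$ such that*
$$\|U\|_{L^2(r\le R)}\le\eta\|r^{-\alpha}(\omega U,\nabla U,U/r)\|_{L^2}+C_\eta\|r^\alpha P_{b,\omega}U\|_{L^2}$$
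*for all $b$, all $\operatorname{Im}\omega\le0$, and all compactly supported $U\in H^1(X)$ with $P_{b,\omega}U\in L^2$.*

*Proof.* By continuity it suffices to treat $\operatorname{Im}\omega<0$. If the claim fails, there are $b_j,\omega_j,U_j$ with
$$\|U_j\|_{L^2(r\le R)}=1,\qquad\|r^{-\alpha}(\omega_jU_j,\nabla U_j,U_j/r)\|\le1/\eta,\qquad\|r^\alpha P_{b_j,\omega_j}U_j\|\to0.$$
The first two conditions bound $\omega_j$. Along a subsequence, $b_j\to b$, $\omega_j\to\omega$, and $U_j\rightharpoonup U$ in $H^1_{loc}$. Then $P_{b,\omega}U=0$, and $U\ne0$ by Rellich's theorem.

Apply Lemma 2.1 for $P_{b_j}$, with $k=0$ and $p=\sigma/4$, to $e^{i\omega_jt}\Theta(r/R_0)U_j$ on $(-\infty,0]$. This is justified by cutting off at a time tending to $-\infty$. The time integrals give the same factor on both sides, and $(p+1)/2=\alpha$. So the norms in (1.3) are bounded uniformly in $j$. Hence $e^{i\omega t}U$ is a mode, a contradiction. ∎

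For the rest of this section, unlabelled norms are spacetime $L^2$ norms.

**Lemma 6.2.** *Let $R,\eta,C_\eta$ be as above, and let $L'>0$. If $\varepsilon$ is small enough, then*
$$\|e^{-\gamma t}w\|_{r\le R}\le2\eta\|e^{-\gamma t}r^{-\alpha}(\partial w,w/r)\|+C_\eta\|e^{-\gamma t}r^\alpha Pw\|$$
*for all $\gamma,t_0\ge0$ and all smooth $w$ supported in $\{t>0,\ |t-t_0|\le L',\ r\le L'\}$.*

*Proof.* For $\gamma\ge R^\alpha/\eta$, use $\gamma\|e^{-\gamma t}w\|_{r\le R}\le\|e^{-\gamma t}\partial_tw\|_{r\le R}$.

For bounded $\gamma$, suppose there are counterexamples $P_j,w_j,\gamma_j$ with $\varepsilon_j\to0$. Translate $t_0$ to $0$, and normalize the first norm on the right to be $1$. Then $w_j$ is bounded in $H^1$, and $P_jw_j$ is bounded in $L^2$. Along a subsequence, $\gamma_j\to\gamma$, the coefficients converge uniformly on the supports to those of some $P_b$, and $w_j\to w$ weakly in $H^1$ and strongly in $L^2$. Since the operators are in divergence form, $P_jw_j\rightharpoonup P_bw$. Thus
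$$\|e^{-\gamma t}w\|_{r\le R}\ge2\eta+C_\eta\|e^{-\gamma t}r^\alpha P_bw\|,\qquad\|e^{-\gamma t}r^{-\alpha}(\partial w,w/r)\|\le1.$$
This contradicts Lemma 6.1, by Plancherel's theorem on the line $\operatorname{Im}\omega=-\gamma$. ∎

**Proof of Theorem C.** First let $k=0$. Assume (2.1). By causality we may cut off $f$ just after time $T$ and continue $u$ as the forward solution for all time. Let $\varpi(t)=e^{-t^2/S^2}$ with $S$ large, let $p=\sigma/2$, and put
$$\mathcal Z=\|\varpi r^{-\alpha}(\partial u,u/r)\|+\|\varpi r^{(p-1)/2}\mathcal Lu\|.$$
This is finite, because $u$ grows at most exponentially.

On each interval $[0,T']$, apply (5.1) to $u$ and Lemma 2.1(b) to $\Theta(r/R_*)u$. Square the resulting bound and integrate against the probability measure $-(\varpi^2)'(T')\,dT'$. This gives
$$\mathcal Z\le C_*\big(\|f\|_{L^2H^\delta}+\|\varpi u\|_{r\le R}\big),\tag{6.1}$$
where $C_*$ and $R$ are independent of $S$ and of $\varepsilon\le c_2\delta$.

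Take $R\le L\ll L'\le S$. Let $\theta\in C_c^\infty(-1,1)$ equal $1$ on $[-\frac12,\frac12]$. For $j\ge0$ put
$$\theta_j=\theta(t/L'-j)\,\theta(r/L'),\qquad w_j=\theta_je^{(t-r)/L}u,\qquad\gamma_j=\frac1L+\frac{2jL'}{S^2}.$$
On the support of $\theta_j$, the weight $e^{-\gamma_jt}e^{t/L}$ is uniformly comparable to a constant multiple of $\varpi$, because $L'\le S$.

For any function $\phi$ of one variable,
$$[\Box,\phi(t-r)]=-2\phi'(t-r)\,\mathcal L.\tag{6.2}$$
Together with (1.1), this gives
$$|e^{-(t-r)/L}Pw_j|\lesssim|f|+\frac1L\Big(|\mathcal Lu|+r^{-\sigma}\big(1+\tfrac rL\big)|(\partial u,u/r)|\Big)+\frac1{L'}|(\partial u,u)|.$$
We also have
$$\frac{r^\alpha}L\big(1+\tfrac rL\big)e^{-r/L}\lesssim L^{-\sigma/8}r^{(p-1)/2},\qquad r^{(p-1)/2-\sigma}\le r^{-\alpha},\qquad r^\alpha e^{-r/L}\lesssim L^4r^{-\alpha-1}.$$
Apply Lemma 6.2 to each pair $w_j,\gamma_j$, normalize the weight to be comparable to $\varpi$, and sum the squares. The supports have bounded overlap, so
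$$\|\varpi u\|_{r\le R}\le C\Big(\eta+C_\eta\big(L^{-\sigma/8}+L^4/L'\big)\Big)\mathcal Z+CC_\eta\|f\|,$$
with $C$ independent of $\eta,L,L',S$.

Choose $\eta$, then $L$, then $L'$, so that the coefficient of $\mathcal Z$ is less than $1/(2C_*)$. Then choose $\varepsilon$ as in Lemma 6.2. By (6.1), $\mathcal Z\lesssim\|f\|_{L^2H^\delta}$ uniformly in $S$. Letting $S\to\infty$ bounds the last term in (5.1). This proves (1.2) for $k=0$.

For $k\ge1$, bound the last term in (5.1) by the case $k=0$, $\delta=1/100$. That case requires only a fixed smallness of $\varepsilon$. The remaining condition is $\varepsilon\le c_2\delta$, so both assertions follow, with $C_k=1/c_2$. ∎

## 7. Kerr: proof of Theorem A

We verify the hypotheses of Theorem C. The geometry is known [WZ, V, D], and we recall it in the form needed.

In this section $r$ is the Boyer–Lindquist radius, $\Delta=r^2-2Mr+\mathfrak a^2$, and $r_+$ is the larger root of $\Delta$. Write the ingoing Kerr coordinates as $(t+r,r,\theta,\varphi)$, with dual variables $(\tau,\xi_r,\xi_\theta,\xi_\varphi)$. Let $x$ have polar coordinates $(r-M+1,\theta,\varphi)$, so that $X=\{r\ge M\}$. The quadratic form $\mathcal G=|x|^2g_b$ is
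$$\mathcal G=\Delta\xi_r^2+2\Pi\xi_r+\mathcal K,\qquad\Pi=(r^2+\mathfrak a^2)\tau+\mathfrak a\xi_\varphi,\qquad\mathcal K=\xi_\theta^2+\Big(\mathfrak a\tau\sin\theta+\frac{\xi_\varphi}{\sin\theta}\Big)^2 .$$
Then (1.1) holds with $\sigma=1$, and $\mathcal G(dt,dt)=-(r^2+\mathfrak a^2\cos^2\theta+2Mr)<0$. Since $\mathcal G(dr,dr)=\Delta$ and $\mathcal G(dt,dr)=2Mr$, we have $H_br<0$ for $M\le r<r_+$.

Dots denote derivatives along $H_{\mathcal G}$. The quantities $\tau,\xi_\varphi,\mathcal K$ are conserved, and on the null cone
$$\dot r^2=4(\Pi^2-\Delta\mathcal K),\qquad\ddot r=2\partial_r(\Pi^2-\Delta\mathcal K).\tag{7.1}$$

**The horizon.** Let $\mathcal R_b=\{r=r_+,\ \tau=\xi_\varphi=\mathcal K=0\}$. On this set
$$H_b\log|\xi_r|=-\frac{\Delta'(r_+)}{2(r_+^2+\mathfrak a^2)}<0.$$
Hence $\varrho_b=(\tau^2+\xi_\varphi^2+\mathcal K)/\xi_r^2$ satisfies (G1). We take $\lambda_b=|\xi_r|$ near $\mathcal R_b$.

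If $\Pi=\mathcal K=0$ at a point, then $\tau=\xi_\varphi=0$. So at a null covector outside $\mathcal R_b$ with $\dot r=0$, we must have $r>r_+$ and $F=\mathcal K>0$, where $F=\Pi^2/\Delta$.

**Trapping.** On $r>r_+$,
$$F'=\frac{2\Pi(r-M)}{\Delta^2}J,\qquad J=\frac{2r\tau\Delta}{r-M}-\Pi,\qquad J'=2\tau\Big(r-\frac{M\Delta}{(r-M)^2}\Big).$$
The last parenthesis is positive. At a critical point of $F$ with $F>0$ we have $J=0$, hence $\tau\Pi>0$, hence $F''>0$. There is at most one such point $r_*$, and it depends smoothly on $b$ and $\xi_\varphi/\tau$.

Let $K_b=\{r=r_*,\ \dot r=0\}$. We use the known facts that $K_b$ is compact and that the flow on it has maximal expansion rate zero, for all $|\mathfrak a|<M$ [D, §3.2]. Near $K_b$ put
$$p_1=\frac{\Delta\xi_r+\Pi}{\sqrt\Delta},\qquad p_2=\operatorname{sgn}(r-r_*)\sqrt{F(r)-F(r_*)}.$$
These functions are smooth, and $\{p_1,p_2\}=\sqrt\Delta\,\partial_rp_2>0$. We have $\mathcal G=p_1^2-p_2^2+(\mathcal K-F(r_*))$, and the last term Poisson commutes with $p_1$ and $p_2$. Hence
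$$\{\mathcal G,p_1\mp p_2\}=\mp2\{p_1,p_2\}(p_1\mp p_2).$$
So the functions $(p_1\mp p_2)/|\tau|$ give $y_\pm$, up to order and sign. Restricting them to $\tau=-a$ changes their bracket only by multiples of $H_by_\pm$, which vanish on $K_b$. This proves (G2). Taking $\lambda_b=|\tau|$ near $K_b$ and patching gives (G3).

**The global flow.** A ray that is unbounded in the past tends to infinity, by (3.1). Consider a ray with $r$ bounded in the past, not lying in $\mathcal R_b$.

If $\xi_r$ is unbounded, the ray accumulates at $\mathcal R_b$, and so tends to it by (G1). Otherwise the covector stays bounded and bounded away from zero, and $r$ is a bounded solution of the one-dimensional Newton equation (7.1). It cannot oscillate, because $F$ has no positive local maximum. So it tends to an equilibrium, and the ray tends to $K_b$.

If such a ray is not in $K_b$, then $r$ moves monotonically away from $r_*$, since $F>\mathcal K$ for all other $r>r_+$. Suppose $r$ had a finite limit as $t\to+\infty$. Then $\dot r=0$ on the limit set in $S^*X$, so the ray would tend to $\mathcal R_b$ in the future. This contradicts (G1), and (G4) follows.

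**Absence of modes.** We use the theorem of Dafermos, Rodnianski and Shlapentokh-Rothman [DRS], in the inhomogeneous form recorded in [DHRT1, §1.1.2] and [DHRT2, §3.1]. It implies that, for some $r_0<r_+$ and every $R$, the forward solution of $P_bw=f$ with compactly supported $f$ satisfies
$$\|w\|^2_{L^2L^2(r_0\le r\le R)}\le C_R\iint|f|\big(|\partial w|+|w|/r+|f|\big)\,dx\,dt.\tag{7.2}$$
By approximation this holds for compactly supported $f\in L^2$.

Let $u=e^{i\omega t}U$ be a mode. We may assume $p\le1/2$ in (1.3). Put
$$w=\Theta\big((t-|x|)/L\big)u,\qquad I=\int_0^{4L}|e^{i\omega t}|^2dt,\qquad s=\tfrac12+\tfrac p4 .$$
For $t\le4L$, the function $w$ is supported in $|x|\le3L$. There, by (6.2), $|P_bw|\lesssim L^{-1}(|\mathcal Lu|+r^{-1}|(\partial u,u/r)|)$. So on this time interval (1.3) gives
$$\|r^sP_bw\|^2\lesssim L^{-p/2}I,\qquad\|r^{-s}(\partial w,w/r)\|^2\lesssim I.$$
Apply (7.2) with $f=1_{t\le4L}P_bw$. For large $L$ we have $w=u$ on $[3L,4L]\times\{r\le R\}$, and $|e^{i\omega t}|$ is nondecreasing. Therefore
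$$\tfrac14I\,\|U\|^2_{L^2(r_0\le r\le R)}\lesssim L^{-p/4}I.$$
Letting $L\to\infty$ shows that $U=0$ on $r\ge r_0$. Every past-directed causal curve leaves $r\le r_0$ in bounded time, so $U=0$ there too. Hence there are no modes, and Theorem C applies. ∎

## 8. The blue shift: proof of Theorem B

**The metric.** Take a circular equatorial null geodesic $r=r_*$, $\theta=\pi/2$, $\varphi=\Omega t$. Its covector $\Xi$ has constant components in the coordinates $(t,r,\theta,\varphi)$, and we choose its sign so that $\tau=-a$. Since $\Xi_t\ne0$ and $\Xi_t+\Omega\Xi_\varphi=0$, both $\Omega$ and $\Xi_\varphi$ are nonzero. Put
$$\Sigma=\varphi-\Omega t+(\Xi_r/\Xi_\varphi)(r-r_*).$$
On the geodesic, $\Sigma=0$ and $d\Sigma=\Xi/\Xi_\varphi$. Let $\chi(r,\theta)$ be a cutoff equal to $1$ near the circle, supported away from the axis and the horizon. Define
$$P=P_b\pm\varepsilon\,\partial_t(\chi\sin\Sigma)\partial_t .$$
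In four dimensions every Lorentzian density $g^{ij}$ equals $|\det\mathbf g|^{1/2}\mathbf g^{ij}$ for a unique metric $\mathbf g$. So $P=|\det\mathbf g|^{1/2}\Box_{\mathbf g}$ for a time-periodic metric as in the theorem.

The Hamiltonian changes by $\pm\varepsilon\chi\tau^2\sin\Sigma$. Along the geodesic, this leaves the equation for the position unchanged, and adds $\mp\varepsilon\tau^2d\Sigma$ to the equation for the covector. So the same curve is a null geodesic of $\mathbf g$, with covector $e^{\varkappa t}\Xi$. For the right choice of sign, $\varkappa=c_0\varepsilon$ with $c_0>0$. Call this ray $z(t)=(x(t),\xi(t))$. Along it, $V\log|\xi|=\varkappa$.

**A wave packet.** As in the Gaussian beam method (see [Sb]), we follow a packet along the ray, here for a logarithmic time. Extend $P$ to $\mathbb R^3$. For $\Lambda\gg1$, solve $Pu=0$ with
$$u(0)=0,\qquad D_tu(0)=\Lambda^{3/4}\phi\big(\Lambda^{1/2}(x-x(0))\big)e^{i\Lambda x\cdot\xi(0)},\qquad0\ne\phi\in C_c^\infty.$$
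Below, $C$ is independent of $\varepsilon$, $k$ and $\Lambda$. The local estimates give
$$\|(u,\partial_tu)(t)\|_{H^{j+1}\times H^j}\lesssim\Lambda^je^{Ct},\qquad j=-1,0,1.$$
Let $v=(D_t+\operatorname{Op}(a'+ie'))u$, and for $j=0,1$ let $w_j=\Lambda^{-j}\operatorname{Op}(nd^{-1/2}|\xi|^{j+1/2})v$. Then $\|w_j(0)\|\approx1$. By (5.2) and (5.3),
$$(\partial_t+iA)w_j=(j+\tfrac12)\operatorname{Op}(V\log|\xi|)w_j+O_{L^2}(\Lambda^{-1}e^{Ct}).\tag{8.1}$$

Let $\pi_1,\dots,\pi_6$ be the components of $(x-x(t))/\langle x-x(t)\rangle$ and $\xi/|\xi|-\xi(t)/|\xi(t)|$. Every degree zero symbol vanishing at $z(t)$ is a combination of the $\pi_i$ whose coefficients are uniformly bounded degree zero symbols. This applies in particular to $V\pi_i$. Commute (8.1) with $\operatorname{Op}(\pi_i)$. Since $\|\operatorname{Op}(\pi_i)w_j(0)\|\lesssim\Lambda^{-1/2}$, Gronwall's inequality gives $\|\operatorname{Op}(\pi_i)w_j(t)\|\lesssim\Lambda^{-1/2}e^{Ct}$. Consequently, for every degree zero symbol $p$,
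$$\operatorname{Op}(p)w_j=p(t,z(t))\,w_j+O_{L^2}(\Lambda^{-1/2}e^{Ct}).$$

Use this with $p=V\log|\xi|$ in (8.1), and then with $p=\chi$. Since $A$ is symmetric,
$$\|\chi w_j(t)\|=e^{(j+1/2)\varkappa t}\|w_j(0)\|+O(\Lambda^{-1/2}e^{Ct}).$$
For $t\le t_\Lambda:=(\log\Lambda)/(4C)$, it follows that $\|\chi v\|_{H^j}\approx\Lambda^je^{(j+1/2)\varkappa t}$ for $j=0,1$. By log-convexity of Sobolev norms, for every integer $k\ge0$,
$$\|\partial u(t)\|_{H^k(X)}+\|u(t)\|_{L^2(\mathbb R^3)}\gtrsim\|\chi v(t)\|_{H^k}\gtrsim\Lambda^ke^{(k+1/2)\varkappa t}.$$
Here $\|u(t)\|_{L^2}=o(1)$, while $\|\partial u(0)\|_{H^{k+\delta}}\lesssim\Lambda^{k+\delta}$. Take $t=t_\Lambda$ and let $\Lambda\to\infty$. Then (1.2) forces
$$\delta\ge\frac{(k+\frac12)\,c_0\,\varepsilon}{4C}.\qquad∎$$
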